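# Study of the convergence of formal relations between analytic functions, in arbitrary characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Analytic germs may satisfy a formal relation and no convergent one, as A.M. Gabrielov discovered in 1971. His rank theorem of 1973 excludes this when the generic rank of the germs equals the dimension of the formal variety which they generate. The theorem is known over complete valued fields of characteristic zero. Its proofs rest on Puiseux expansions, which are not available in characteristic $p$. We establish it over every complete valued field (Theorem 1.6). The proof adapts the strategy used by J. Merker for the formal CR reflection mapping: we substitute convergent data for divergent data, check by uniqueness that the relevant invariant is unchanged, and carry convergence along chains. We deduce convergence criteria for formal varieties and for composite functions.

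**Contents**

1. Introduction
2. Preliminaries: formal, convergent and algebraic series
3. Chains of curves above a point of an algebraic variety
4. Substitution of a polynomial equation for the formal equation
5. Convergence of the minimal polynomial

## §1. Introduction

We present two statements, Theorems 1.6 and 1.7, and two applications, Corollaries 1.10 and 1.11. Section 3 concerns algebraic varieties only and may be read first.

### 1.1. The three ranks of an analytic morphism

Let $k$ be a field of any characteristic, complete for a nontrivial absolute value. A series $\sum f_\alpha x^\alpha\in k[[x]]$ *converges* if $|f_\alpha|\le C^{|\alpha|+1}$ for some $C$. Convergent series form the ring $k\{x\}$, and an *analytic algebra* is a nonzero quotient of such a ring.

Let $A$ be an analytic algebra, let $u=(u_1,\dots,u_s)$, and let $\varphi:A\to k\{u\}$ be a morphism, that is, a substitution of convergent series without constant term. Its completion is $\widehat\varphi:\widehat A\to k[[u]]$. Write $\operatorname{in}(g)$ for the homogeneous part of lowest degree of a nonzero series $g$. The *generic*, *formal* and *analytic ranks* of $\varphi$ are

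$$
\begin{aligned}
r_1(\varphi)&:=\operatorname{tr.deg}_k\,k\big(\operatorname{in}\varphi(f):\ f\in A,\ \varphi(f)\ne0\big),\\
r_2(\varphi)&:=\dim \widehat A/\ker\widehat\varphi,\qquad r_3(\varphi):=\dim A/\ker\varphi .
\end{aligned}\tag{1.2}
$$

By truncation, one obtains the same initial forms from $\widehat A$, or from polynomials in the generators of $A$. One always has $r_1\le r_2\le r_3$.

In characteristic zero, $r_1$ is the generic rank of the Jacobian matrix. In characteristic $p$ that matrix gives rank zero to the finite map $u\mapsto u^p$, and one uses instead the definition (1.2), which is the geometric rank of [Ro09].

### 1.3. Divergent relations

A. Grothendieck asked whether an injective morphism of analytic algebras has an injective completion [Gr61]. Gabrielov answered negatively [Ga71], starting from an example of Osgood. Here is a version of their construction over any $k$.

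The series $h(v)=\sum_{n\ge1}v^{n!}$ is transcendental over $k(v)$. Hence $\varphi=(u,uv,uh(v))$ annihilates no nonzero element of $k[[x_1,x_2,x_3]]$. Counting dimensions, choose forms $H_n(x)$ of degree $n$, whose largest coefficient has absolute value $1$, such that $H_n(1,v,h(v))$ vanishes to order at least $n^2/2$.

If $|a|>1$, the series $g=\sum_{n\ge1}a^{n^2}H_n$ diverges, whereas $g\circ\varphi$ converges. The formal relations between the four convergent series $(\varphi,g\circ\varphi)$ are the multiples of $x_4-g$, and their ranks are $2,3,4$. So $r_2=r_3$ requires a hypothesis in every characteristic.

### 1.4. Earlier results

Over $\mathbb C$, Gabrielov proved that $r_1=r_2$ implies $r_2=r_3$ [Ga73]. The case in which $A$ is regular and $r_1=\dim A$ is much easier. It and related statements were studied by Abhyankar and van der Put [AvdP70], Moussu and Tougeron [MT76], and Eakin and Harris [EH77]. Milman treated polynomial morphisms [Mi78].

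Tougeron proposed another approach to the general theorem [To90]. Belotto da Silva, Curmi and Rond gave a complete proof along these lines [BCR21], and then extended the theorem to all complete valued fields of characteristic zero [BCR22].

In positive characteristic, the closest work is that of Rond [Ro09]. It contains the regular case just mentioned and the analogue for algebraic power series. To our knowledge, the general statement has remained open there.

The obstacle is wild ramification. The proofs in characteristic zero expand the roots of a polynomial in fractional power series, by the theorems of Newton–Puiseux and Abhyankar–Jung. Now

$$T^p-x_1^{p-1}T-x_2$$

is irreducible and separable, and its discriminant is a monomial. Yet it has no root in any $k[[x_1^{1/n},x_2^{1/n}]]$, because the separable degree of this extension is prime to $p$.

### 1.5. Main result

**Theorem 1.6.** *Let $k$ be a complete valued field of arbitrary characteristic, and let $\varphi:A\to k\{u\}$ be a morphism of analytic algebras. If $r_1(\varphi)=r_2(\varphi)$, then $r_2(\varphi)=r_3(\varphi)$.*

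We shall deduce it from the following statement. Let $x=(x_1,\dots,x_r)$, $r\ge1$. A morphism $k\{x\}\to k\{u\}$ of generic rank $r$ has an injective completion, so we may regard $k[[x]]$ as a subring of $k[[u]]$.

**Theorem 1.7.** *Let $\varphi:k\{x\}\to k\{u\}$ have generic rank $r$. If $y\in k\{u\}$ is integral over $k[[x]]$, then its minimal polynomial $P\in k[[x]][T]$ belongs to $k\{x\}[T]$.*

No separability is assumed, either on $\varphi$ or on $y$. The difficulty is that one root of $P$ is known to converge, while the coefficients of $P$ involve all the roots.

### 1.8. Substitution and chains

Merker [Me04] proves the convergence of the reflection mapping attached to a formal CR map which may itself diverge. He replaces the divergent map by a convergent solution of the same equations, and a uniqueness principle shows that the reflection mapping does not change. He then passes from each Segre chain to the next, minimality ensuring that the chains reach everywhere.

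We borrow this strategy, although we use no theorem of that paper.

1. We replace $P$ by a polynomial truncation $P_M$. On a suitable algebraic modification of $(k^r,0)$, uniqueness in Hensel's lemma shows that $P$ and $P_M$ define the same branched covering. Thus $y$ becomes a formal function on an *algebraic* germ $(V,v)$.
2. We choose the modification so that $P$ stays irreducible. Then $(V,v)$ is analytically irreducible, and this property plays the role of minimality.
3. We carry the convergence of $y$ along chains of curves lying above $v$, until all the roots of $P$ are reached.

The first step uses a lemma of Krasner–Tougeron type. Propagating convergence along an exceptional divisor, with poles of linearly growing order, is an idea already present in [To90] and [BCR21]. What we add is the passage to a single algebraic germ which retains the irreducibility of $P$ (Propositions 4.7 and 4.9). It makes all expansions of roots unnecessary.

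### 1.9. Applications

**Corollary 1.10.** *Let $\mathfrak p\subset k[[\xi]]$ be a prime ideal with $\dim k[[\xi]]/\mathfrak p=r$. If $\widehat\varphi(\mathfrak p)=0$ for some morphism $\varphi:k\{\xi\}\to k\{u\}$ of generic rank $r$, then $\mathfrak p$ is generated by convergent series.*

**Corollary 1.11.** *Under the hypotheses of Theorem 1.6,*

$$\ker\widehat\varphi=(\ker\varphi)\widehat A\qquad\text{and}\qquad\widehat\varphi(\widehat A)\cap k\{u\}=\varphi(A).$$

### 1.12. Final remark

In characteristic zero these statements are known, and only the proof is new. In positive characteristic they cover imperfect fields such as $\mathbb F_q((t))$. The argument does not depend on the characteristic.

## §2. Preliminaries: formal, convergent and algebraic series

### 2.1. Results quoted

By a *variety* we mean an integral quasi-projective scheme over an algebraically closed field. Points are closed points. We shall use the following facts.

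**(Q1)** The ring $k\{x\}$ is regular, local and henselian, and the inverse function theorem holds. A morphism of analytic algebras is finite if its fibre has dimension zero, and surjective if it is surjective on cotangent spaces [GR71].

**(Q2)** The completion of an analytic algebra which is a domain is a domain. This follows from henselianity and excellence; for the latter in the nonarchimedean case, see [Co99, §1.1]. We use (Q2) only for the example and the corollaries.

**(Q3)** If a nontrivial discrete valuation of its fraction field dominates a noetherian local domain $S$, the residue extension has transcendence degree at most $\dim S-1$ [Ab56].

**(Q4)** In a complete noetherian local ring, a decreasing sequence of ideals with zero intersection tends to zero adically. Consequently the image of a local homomorphism $k[[x]]\to k[[u]]$ is closed. Also, the completion of a normal variety at a point is a normal domain [ZS60, Ch. VIII].

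**(Q5)** If an ideal $I$ of a regular ring is generated by $r+1$ elements, the integral closure of $I^j$ is contained in $I^{j-r}$ for $j\ge r+1$ [LS81].

**(Q6)** Every variety is the image of a smooth variety under a proper, generically finite morphism [dJ96, Theorem 4.1].

Suppose that $f_1,\dots,f_r\in A$ have images with algebraically independent initial forms, of degrees $d_1,\dots,d_r$. The quotients

$$g_i:=f_i^{d_r}/f_r^{d_i}\qquad(1\le i\le r-1)$$

have order zero in $u$, and their residues for the order valuation are algebraically independent. By (Q3), $r_1\le r_2$. The inequality $r_2\le r_3$ holds because $\widehat A/\ker\widehat\varphi$ is a quotient of the completion of $A/\ker\varphi$.

### 2.2. Two criteria of convergence

**Lemma 2.3.** *Let $\chi:k\{\zeta_1,\dots,\zeta_r\}\to k\{u_1,\dots,u_s\}$ have a fibre of dimension at most $s-r$. If $F\in k[[\zeta]]$ and $\widehat\chi(F)$ converges, then $F$ converges.*

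*Proof.* After restriction to a general linear subspace, $s=r$ and the fibre has dimension zero. Then $k\{u\}$ is finite over $k\{\zeta\}$. Both rings being regular of dimension $r$, it is free, with a basis containing $1$. The same elements form a basis of $k[[u]]$ over $k[[\zeta]]$. The coordinate of $\widehat\chi(F)$ along $1$ is $F$, and it lies in $k\{\zeta\}$. ∎

Suppose now that $k$ is algebraically closed, and let $U\subset k^r$ be a closed polydisc. Cauchy's inequalities and a translation give a constant $C$ such that

$$|f_\alpha|\le C^d\sup_U|f|\tag{2.4}$$

for every polynomial $f=\sum f_\alpha\zeta^\alpha$ of degree at most $d$, with $d\ge1$. The next lemma is classical.

**Lemma 2.5.** *If $k$ is algebraically closed, a series $F\in k[[\zeta]]$ which converges on every line through the origin is convergent.*

*Proof.* Let $F_j$ be its homogeneous parts. The closed sets

$$\{e\in k^r:\ |F_j(e)|\le n^{j+1}\ \text{for all }j\},\qquad n\in\mathbb N,$$

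cover $k^r$. By Baire's theorem one of them contains a polydisc. Apply (2.4). ∎

### 2.6. Approximate roots

**Lemma 2.7.** *Let $(O,\mathfrak n)$ be a henselian local domain, $Q\in O[T]$, $y\in O$ and $0\neq\delta\in O$. If $Q'(y)$ divides $\delta$ and $Q(y)\in\delta^2\mathfrak n$, then $Q$ has exactly one root in $y+\delta\mathfrak n$.*

*Proof.* The polynomial $Q(y+\delta H)/(\delta Q'(y))$ in $H$ has coefficients in $O$. Its constant term is in $\mathfrak n$ and its linear coefficient is $1$. It therefore has exactly one root in $\mathfrak n$. ∎

### 2.8. Proofs of Theorem 1.6 and of its corollaries

We admit Theorem 1.7 for the moment. Put $r:=r_1=r_2$. The case $r=0$ is trivial, so assume $r\ge1$.

Choose $x_1,\dots,x_r\in A$ whose images form a system of parameters of $S:=\widehat\varphi(\widehat A)$. Then $S$ is a finite extension of $k[[x]]$. Every nonzero $g\in S$ satisfies a nontrivial equation $\sum a_ig^i=0$ with $a_i\in k[[x]]$. The terms of lowest order in $u$ show that $\operatorname{in}(g)$ is algebraic over the field generated by the initial forms of elements of $k[[x]]$. So $k\{x\}\to k\{u\}$ has generic rank $r$.

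By Theorem 1.7, each generator $\xi_j$ of the maximal ideal of $A/\ker\varphi$ satisfies a monic equation $P_j(x,\xi_j)=0$ with convergent coefficients. Since $P_j(0,T)$ is a power of $T$ times a unit of $k\{T\}$, the element $\xi_j$ is nilpotent modulo $(x_1,\dots,x_r)$. Hence $r_3\le r$, which proves Theorem 1.6.

By (Q2), the completion of $A/\ker\varphi$ is a domain of dimension $r$. It maps onto $S$, which has the same dimension, so it equals $S$. This is the first equality of Corollary 1.11. In Corollary 1.10 we have $r=r_1\le r_2\le r$, whence $\mathfrak p=\ker\widehat\varphi$, and the same equality concludes.

Finally, let $g\in S\cap k\{u\}$, with $g(0)=0$. Extend $\varphi$ to $\varphi':A\{T\}\to k\{u\}$ by $T\mapsto g$. The image of $\widehat{\varphi'}$ is again $S$, so $r_1(\varphi')=r_2(\varphi')$. The analytic algebras $\varphi(A)\subset\varphi'(A\{T\})$ thus both have completion $S$. They coincide by (Q1), and $g\in\varphi(A)$. ∎

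## §3. Chains of curves above a point of an algebraic variety

### 3.1. Definitions

In this section $k$ is algebraically closed. At a smooth point $q$ of a variety $Y$, an element of $\widehat{\mathcal O}_{Y,q}$ *converges* if it does so in étale coordinates. This does not depend on the coordinates, and it is preserved by pullback under morphisms of smooth varieties.

Let $(V,v)$ be a pointed affine variety of dimension $r\ge1$.

- An *arc* is a morphism $(\Gamma,b)\to(V,v)$ from a smooth pointed algebraic curve.
- A *chart* is a birational morphism $(Y,q)\to(V,v)$ from a smooth pointed variety.

Charts exist: take the smooth locus of the normalized blowing-up of $v$, and a general point of an exceptional divisor. We say that $F\in\widehat{\mathcal O}_{V,v}$ converges along an arc, or in a chart, if its pullback converges at the marked point.

**Theorem 3.2.** *Assume that $\widehat{\mathcal O}_{V,v}$ is a domain. For $F\in\widehat{\mathcal O}_{V,v}$, the following properties are equivalent:*

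1. *$F$ converges in one chart;*
2. *$F$ converges along every arc;*
3. *$F$ converges in every chart.*

### 3.3. Growth of functions on a curve

We first prove an inequality of Bernstein–Walsh type, in a form valid over $k$.

**Lemma 3.4.** *Let $\Gamma$ be a smooth affine curve, with smooth completion $\overline\Gamma$. Let $b_0,b_1\in\Gamma$, and let $U$ be a neighbourhood of $b_0$ for the topology of the absolute value. There is a constant $C$ such that*

$$|f(b_1)|\le C^d\sup_U|f|$$

*for every $d\ge1$ and every $f\in\mathcal O(\Gamma)$ with poles of order at most $d$ on $\overline\Gamma\setminus\Gamma$.*

*Proof.* We may assume $b_1\ne b_0$. Since $\overline\Gamma\setminus\{b_0\}$ is affine, it carries a regular function $g$ which equals $1$ at $b_1$ and vanishes on $\overline\Gamma\setminus\Gamma$. Put $h:=1/g$, and let $n$ be the degree of $h:\overline\Gamma\to\mathbb P^1$. The fibre $h^{-1}(0)$ is the single point $b_0$, and all fibres over finite values lie in $\Gamma$.

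For $f$ as in the statement, let $T^n+e_1T^{n-1}+\dots+e_n$ be its characteristic polynomial over $k(h)$. The $e_i$ are polynomials in $h$. At a finite value of $h$, the roots are the values of $f$ on the fibre, counted with multiplicities. As $g^df$ is regular above $h=\infty$, we have $\deg e_i\le id$.

Apply this first to affine coordinates of $\Gamma$ vanishing at $b_0$. Their characteristic polynomials reduce to $T^n$ at $h=0$. So there is a closed disc $|h|\le\rho$ whose whole preimage lies in $U$.

On this disc, $|e_i|\le2^n(\sup_U|f|)^i$. By (2.4), it follows that $|e_i(1)|\le C_1^{id}(\sup_U|f|)^i$, with $C_1$ independent of $f$ and $d$. Since $f(b_1)$ is a root at $h=1$, we conclude by

$$|f(b_1)|\le2\max_i|e_i(1)|^{1/i}.\qquad∎$$

### 3.5. Convergence along one curve

**Proposition 3.6.** *Let $Z$ be a smooth variety, $\pi:Z\to\mathbb A^m$ a morphism and $F\in k[[\xi_1,\dots,\xi_m]]$. Let $\kappa:\Gamma\to Z$ be a morphism from a smooth irreducible curve, with $\pi\circ\kappa\equiv0$. If $\pi^*F$ converges at one point $\kappa(b_0)$, it converges at every point $\kappa(b_1)$.*

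*Proof.* Choose an open set $Z^\circ$ containing $\kappa(b_0)$ and $\kappa(b_1)$, with an étale morphism $\zeta:Z^\circ\to\mathbb A^{\dim Z}$. Replace $\Gamma$ by an affine open subset of $\kappa^{-1}(Z^\circ)$ containing $b_0$ and $b_1$.

Since $\zeta$ is étale, the map $(b,\tau)\mapsto\zeta(\kappa(b))+\tau$ has a unique lifting to $Z^\circ$ which is formal in $\tau$ and extends $\kappa$. Composing it with $\pi$, we obtain series

$$p_i(b,\tau)=\sum_{|\alpha|\ge1}p_{i,\alpha}(b)\,\tau^\alpha,\qquad p_{i,\alpha}\in\mathcal O(\Gamma).$$

For fixed $b$, they are the Taylor series of the components of $\pi$ at $\kappa(b)$. Write

$$F(p(b,\tau))=\sum_\alpha F_\alpha(b)\,\tau^\alpha .$$

We must bound $|F_\alpha(b_1)|$ exponentially.

*Poles.* Let $e\in\overline\Gamma\setminus\Gamma$, and let $K_e$ be the completion of $k(\Gamma)$ for the order at $e$. The morphism $\kappa$ defines a $K_e$-point of $Z^\circ$. By the inverse function theorem over the valued field $K_e$, the $p_i$ converge over $K_e$. This says that $p_{i,\alpha}$ has poles of order at most $L|\alpha|$, for some integer $L$ which we take independent of $e$.

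Each $F_\alpha$ is a $k$-linear combination of products $p_{i_1,\alpha_1}\cdots p_{i_l,\alpha_l}$ with $\alpha_1+\dots+\alpha_l=\alpha$. Its poles therefore have order at most $L|\alpha|$.

*Size near $b_0$.* By hypothesis $G(\tau):=F(p(b_0,\tau))$ converges. Let $\sigma\mapsto b(\sigma)$ be a convergent parametrization of $\Gamma$ at $b_0$, and put $\eta(\sigma):=\zeta(\kappa(b(\sigma)))-\zeta(\kappa(b_0))$. Uniqueness of étale liftings gives $p(b(\sigma),\tau)=p(b_0,\eta(\sigma)+\tau)$. Hence

$$\sum_\alpha F_\alpha(b(\sigma))\,\tau^\alpha=G(\eta(\sigma)+\tau),\tag{3.7}$$

and the right side converges in $(\sigma,\tau)$. The $F_\alpha$ are polynomials in the affine coordinates of $\Gamma$, so their Taylor series in $\sigma$ represent them on a disc independent of $\alpha$. Thus $\sup_U|F_\alpha|\le C^{|\alpha|+1}$ on a fixed neighbourhood $U$ of $b_0$.

Lemma 3.4, with $d=L|\alpha|$, gives the required bound at $b_1$. ∎

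### 3.8. Chains of arbitrary length: proof of Theorem 3.2

The implication (3) ⇒ (1) is trivial. For (2) ⇒ (3), take étale coordinates centred at the marked point of a chart. The preimages of the lines through the origin are arcs, so Lemma 2.5 applies.

Assume (1), for a chart $(Y,q)$. Embed $Y$ as an open subset of a variety $\overline Y$ projective over $V$. By (Q6), there is a proper, surjective, generically finite morphism $Z\to\overline Y$ with $Z$ smooth. Let $\pi:Z\to V$ be the composite. Choose $q'\in Z$ above $q$, and let $D$ be the connected component of $\pi^{-1}(v)$ containing $q'$.

The series $\pi^*F$ converges at $q'$. As $D$ is connected and projective, each of its points is joined to $q'$ by a chain of irreducible curves in $D$. Embed $V$ in $\mathbb A^m$ with $v=0$, and lift $F$ to $k[[\xi]]$. Applying Proposition 3.6 successively to the normalizations of these curves, we see that *$\pi^*F$ converges at every point of $D$*.

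It remains to lift an arbitrary arc $(\Gamma,b)\to(V,v)$ to an arc centred on $D$. Let $Z\to V'\to V$ be the Stein factorization, so that $D$ is the fibre of a point $v'\in V'$.

The ring $\widehat{\mathcal O}_{V',v'}$ is finite over $\widehat{\mathcal O}_{V,v}$, and both have dimension $r$. Because the latter is a domain, the induced map of spectra is surjective. It stays surjective after base change to $\widehat{\mathcal O}_{\Gamma,b}$. Hence $V'\times_V\Gamma$, which is finite over $\Gamma$, has dimension one at $(v',b)$. Normalizing a component through this point, we obtain an arc $(\Gamma_1,b_1)\to(V',v')$ which covers the given one.

Since $Z\to V'$ is proper and surjective, this arc lifts to $Z$ after a further finite covering $(\Gamma_2,b_2)\to(\Gamma_1,b_1)$. The image of $b_2$ lies in $D$. So $F$ converges on $(\Gamma_2,b_2)$, and then on $(\Gamma,b)$ by Lemma 2.3. ∎

### 3.9. The start of the chain

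Write $u=(u_1,u')$, and let $\nu$ be the order in $u_1$.

**Lemma 3.10.** *Let $\psi:\mathcal O(V)\hookrightarrow k\{u\}$ be an injective homomorphism of $k$-algebras which sends the maximal ideal of $v$ into $(u_1)$. Suppose that there are $g_1,\dots,g_{r-1}\in k(V)$, with $\nu(g_i)=0$, whose restrictions $\bar g_i$ to $\{u_1=0\}$ are algebraically independent rational functions of $u'$. If $F\in\widehat{\mathcal O}_{V,v}$ and $\widehat\psi(F)$ converges, then $F$ converges in some chart.*

*Proof.* The normalization of $\mathcal O(V)[g_1,\dots,g_{r-1}]$ lies in the valuation ring of $\nu$. On the corresponding normal variety, the centre of $\nu$ lies above $v$ and has dimension $r-1$, because the $\bar g_i$ are independent. It therefore meets the smooth locus. Let $Y$ be a smooth affine open subset which meets it.

The generators of $\mathcal O(Y)$ become quotients of convergent series whose denominators are not divisible by $u_1$. Fix a nonzero $t\in\mathcal O(V)$ vanishing at $v$, and write $\psi(t)=u_1^et_1$ with $e\geq1$ and $t_1(0,u')\not\equiv0$. Choose $b\in k^{s-1}$, as small as we wish, such that:

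- neither these denominators nor $t_1$ vanish at $(0,b)$;
- the dominant rational map $\bar g:\mathbb A^{s-1}\dashrightarrow\mathbb A^{r-1}$ is regular at $b$, with a fibre of dimension $s-r$ there.

Then $\psi$ lifts to a convergent map $\psi_b:(k^s,(0,b))\to(Y,q)$, with $q$ above $v$. Its fibre is contained in $\{u_1=0,\ \bar g(u')=\bar g(b)\}$, and so has dimension at most $s-r$.

Write $\widehat\psi(F)=\sum F_j(u')u_1^j$. Since $\psi$ sends $\{u_1=0\}$ to $v$, each $F_j$ is a polynomial in finitely many coefficients of the expansion of $\psi$ in powers of $u_1$. These coefficients converge on a common polydisc. Consequently, for small $b$, the formal pullback of $F$ by $\psi_b$ is the re-expansion at $(0,b)$ of the convergent series $\widehat\psi(F)$. By Lemma 2.3, $F$ converges in the chart $(Y,q)$. ∎

### 3.11. Summary

On an analytically irreducible *algebraic* germ, a formal function which converges after one substitution as in Lemma 3.10 converges along all arcs. We now have to construct such a germ from the formal polynomial $P$.

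## §4. Substitution of a polynomial equation for the formal equation

### 4.1. Preliminary

We begin the proof of Theorem 1.7 with three reductions.

*We may assume $k$ algebraically closed.* Let $K$ be the completion of an algebraic closure of $k$. The generic rank is still $r$ over $K$. Let $Q$ be the minimal polynomial of $y$ over $K[[x]]$; it divides $P$. Apply a $k$-linear projection $K\to k$, coefficient by coefficient, to the identity $Q(y)=0$. The result is a monic equation of the same degree over $k[[x]]$. Hence $Q=P$.

*We may assume $P$ separable.* In characteristic $p$, write $P(T)=P_0(T^{p^e})$ with $P_0$ separable, and replace $y$ by $y^{p^e}$.

Put $R:=k[[x]]$, with maximal ideal $\mathfrak m$. Let $n$ be the degree of $P$, and let $\Delta\ne0$ be its discriminant.

*We may blow up the source.* Make the substitution

$$u\longmapsto\big(u_1,\ u_1(b_2+u_2),\ \dots,\ u_1(b_s+u_s)\big),$$

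where the initial form of $\widehat\varphi(\Delta)$ does not vanish at $(1,b_2,\dots,b_s)$. A series with initial form $H$ of degree $d$ becomes $u_1^dH(1,b+u')+O(u_1^{d+1})$. So the substitution is injective and does not change $P$. Keeping the same letters, and omitting $\widehat\varphi$, we now have

$$R\subset k[[u]],\qquad x_i\in u_1k\{u\},\qquad y\in k\{u\},\qquad\Delta=u_1^c\cdot(\text{unit}).\tag{4.2}$$

Moreover, the quotients $g_1,\dots,g_{r-1}$ of §2.1, formed with polynomials $f_i\in k[x]$, satisfy $\nu(g_i)=0$. Their restrictions to $\{u_1=0\}$ are algebraically independent rational functions of $u'$.

We write $\mathfrak m_u$ for the maximal ideal of $k[[u]]$.

### 4.3. The varieties $W_M$

For each integer $M>c$, choose a monic polynomial $P_M\in k[x][T]$ of degree $n$ with

$$P_M\equiv P\pmod{\mathfrak m^{2rM}}.$$

Its discriminant $\Delta_M$ is congruent to $\Delta$ modulo $\mathfrak m^{2rM}$. So $\Delta_M$ is $u_1^c$ times a unit of $k\{u\}$. Define

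$$z_i:=\frac{x_i^M}{\Delta_M},\qquad A_M:=k[x,z_1,\dots,z_r]\subset k(x).$$

By (4.2), $z_i\in u_1^{M-c}k\{u\}$.

Let $B_M$ be the normalization of $A_M$. It lies in $k[x,1/\Delta_M]$, hence in $k\{u\}[1/u_1]$. Being integral over $A_M$, it lies in $k\{u\}$.

Put $W_M:=\operatorname{Spec}B_M$. This normal variety is birational over $\mathbb A^r$. The prime ideal $\{\nu>0\}$ of $B_M$ lies over the maximal ideal $(x,z)$ of $A_M$, so it defines a point $w\in W_M$. Let

$$R_M:=\widehat{\mathcal O}_{W_M,w},$$

with maximal ideal $\mathfrak n_M$. By (Q4), it is a normal domain of dimension $r$.

The homomorphism $R_M\to k[[u]]$ is injective. Indeed, $\nu$ dominates its image, with residue transcendence degree at least $r-1$, so the image has dimension at least $r$ by (Q3). Thus

$$R\subset R_M\subset k[[u]].$$

Since $\mathfrak m^{rM}\subset(x_1^M,\dots,x_r^M)$ and $x_i^M=\Delta_Mz_i$, we have

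$$\mathfrak m^{2rM}\subset\Delta_M^2\,\mathfrak n_M.\tag{4.4}$$

In this sense $R_M$ is large enough to absorb the difference between $P$ and $P_M$. The next lemma shows that it is nevertheless close to $R$.

**Lemma 4.5.** *One has $\Delta_M^r\,R_M\subset R+\mathfrak m_u^{M-c}$.*

*Proof.* Let $I:=(\Delta_M,x_1^M,\dots,x_r^M)\subset k[x]$, so that $A_M=\bigcup_jI^j/\Delta_M^j$. Clearing denominators in an equation of integral dependence, we can write any element of $B_M$ as $f/\Delta_M^j$, with $j\ge r+1$ and $f$ integral over $I^j$. By (Q5), $f\in I^{j-r}$. Hence $\Delta_M^rB_M\subset A_M$.

Every element of $A_M$ is a polynomial in $x$ plus a combination of the $z_i$, so $A_M\subset R+\mathfrak m_u^{M-c}$. This subgroup of $k[[u]]$ is open, hence closed, and $B_M$ is dense in $R_M$. ∎

### 4.6. Persistence of irreducibility

**Proposition 4.7.** *There exists $M>c$ such that $P$ is irreducible over the fraction field of $R_M$.*

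*Proof.* Let $Q_M$ be the minimal polynomial of $y$ over this field. It divides $P$, and it has coefficients in $R_M$, since that ring is normal. Now $P$ has only finitely many monic divisors over the fraction field of $k[[u]]$. So there is a single polynomial $Q$ with $Q_M=Q$ for infinitely many $M$.

Let $a$ be a coefficient of $Q$. For these values of $M$, Lemma 4.5 and the congruence $\Delta_M\equiv\Delta$ give

$$\Delta^ra\in R+\mathfrak m_u^{M-c}.$$

By (Q4), $R$ is closed in $k[[u]]$, so $\Delta^ra\in R$. Thus $Q$ has coefficients in the fraction field of $R$, over which $P$ is irreducible. Therefore $Q=P$. ∎

From now on we fix such an $M$.

### 4.8. The uniqueness principle

**Proposition 4.9.** *The polynomial $P_M$ has a convergent root $\theta\in k\{u\}$ such that $R_M[\theta]=R_M[y]$ in $k[[u]]$.*

*Proof.* Any subring $O$ of $k[[u]]$ which is finite over $R_M$ is a complete local domain. Its maximal ideal $\mathfrak n$ is $O\cap\mathfrak m_u$. By (4.4), the coefficients of $P-P_M$, as well as $\Delta-\Delta_M$, belong to $\Delta_M^2\mathfrak n$. In particular $\Delta$ and $\Delta_M$ differ by a unit. Recall also that the derivative of a monic polynomial at a root divides the discriminant.

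Take first $O=R_M[y]$. Then $P'(y)$ divides $\Delta_M$, and so does $P_M'(y)$, which differs from $P'(y)$ by a unit. Moreover

$$P_M(y)=(P_M-P)(y)\in\Delta_M^2\mathfrak n.$$

Lemma 2.7 provides a root $\theta\in y+\Delta_M\mathfrak n$ of $P_M$, lying in $R_M[y]$.

The series $P_M(y)$, $P_M'(y)$ and $\Delta_M$ converge, and $\Delta_M$ is $u_1^c$ times a unit. So the hypotheses of Lemma 2.7 also hold in $k\{u\}$, and $P_M$ has a convergent root in $y+\Delta_M\mathfrak m_u$. By uniqueness in $k[[u]]$, this root is $\theta$.

Now exchange the two polynomials, and take $O=R_M[\theta]$. The same reasoning provides a root $y_1\in R_M[\theta]$ of $P$, lying in $\theta+\Delta_M\mathfrak m_u$. But $y$ is also a root of $P$ in this set. By uniqueness in $k[[u]]$, we get $y=y_1\in R_M[\theta]$. ∎

## §5. Convergence of the minimal polynomial

### 5.1. Convergence of $y$ along all arcs

By Propositions 4.7 and 4.9, the domain $S:=R_M[\theta]=R_M[y]$ has rank $n$ over $R_M$. Both $P$ and $P_M$ are monic of degree $n$, so

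$$S\cong R_M[T]/(P)\cong R_M[T]/(P_M).\tag{5.2}$$

In particular $P_M$ is irreducible over $k(x)$. We may therefore introduce the affine variety

$$V:=\operatorname{Spec}B_M[T]/(P_M)=\operatorname{Spec}B_M[\theta],$$

which is finite over $W_M$.

The product of its completed local rings at the points above $w$ is $S$. As $S$ is a domain, there is exactly one such point $v$, and $\widehat{\mathcal O}_{V,v}=S$. Thus $(V,v)$ is an analytically irreducible algebraic germ, and $y$ is a formal function on it.

Since $\theta$ converges, we have an inclusion $\psi:\mathcal O(V)\subset k\{u\}$. The prime ideal $\{\nu>0\}$ lies above $w$, so it is the maximal ideal of $v$. The functions $g_i$ of §4.1 satisfy the hypothesis of Lemma 3.10, and the image of the formal function $y$ under $\widehat\psi$ is the given convergent series. Lemma 3.10 and Theorem 3.2 now show that *$y$ converges along every arc of $(V,v)$.*

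### 5.3. Final proof

Let $a\in R$ be a coefficient of $P$, and let $\gamma:(\Gamma,b)\to(W_M,w)$ be an arc, with $\Gamma$ affine. We first show that $a$ converges along $\gamma$.

By Lemma 2.3 we may replace $\Gamma$ by a finite covering. We may thus assume that

$$\gamma^*P_M=\prod_{j=1}^n(T-\theta_j),\qquad\theta_j\in\mathcal O(\Gamma).$$

Each pair $\gamma_j:=(\gamma,\theta_j)$ is an arc of $V$. It is centred at $v$, the only point above $w$.

By (5.2), $P$ is the characteristic polynomial of multiplication by $y$ on the free $R_M$-module $R_M[T]/(P_M)$. Characteristic polynomials commute with base change, so

$$\gamma^*P=\prod_{j=1}^n\big(T-\gamma_j^*y\big).$$

All the $\gamma_j^*y$ converge, by §5.1. Hence $\gamma^*a$ converges.

So $a$ converges along every arc of $(W_M,w)$. By Theorem 3.2, it converges in a chart of $(W_M,w)$. Since $W_M\to\mathbb A^r$ is birational, this is also a chart of $(\mathbb A^r,0)$. Applied to $(\mathbb A^r,0)$, Theorem 3.2 shows that $a$ converges in every chart, and in particular in the identity chart. This means that $a\in k\{x\}$.

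Theorem 1.7 is proved. By §2.8, so are Theorem 1.6 and Corollaries 1.10 and 1.11. ∎
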